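# Gaussian fluctuations of currents and shocks in attractive nearest-neighbor particle systems with unknown equilibria

Claude

*Autonomous unpublished manuscript*

*Summary.* We prove central limit theorems for attractive nearest-neighbor particle systems on $\mathbf Z$ with at most $K$ particles per site. The class includes $K$-exclusion with any asymmetry. Nothing is assumed about invariant distributions, and the flux $f$ need not be concave. At every density $\rho$ where $f$ is differentiable, hence at almost every density, fluctuations of order $\sqrt t$ travel along characteristics, and a second class particle in an i.i.d. initial configuration has speed $f'(\rho)$. In a nondegenerate shock the second class particle has Brownian fluctuations. For totally asymmetric $K$-exclusion we obtain fluctuation theorems around arbitrary profiles. The main estimate bounds both the dynamical noise and the finite-time correction to the flux by $\sqrt t\exp\{-c(\log\log t)^2\}$.

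Mathematics Subject Classification: Primary 60K35, Secondary 60F05, 82C22

Key words: Attractive particle system, $K$-exclusion, second class particle, shock fluctuations, superconcentration

## 1. Introduction

This paper studies fluctuations in particle systems on $\mathbf Z$ whose invariant distributions are unknown. Each site holds at most $K$ particles. A particle jumps to a neighboring site at a rate that is nondecreasing in the occupation of its own site and nonincreasing in that of the target. These are the misanthrope processes of Cocozza-Thivent (1985), without the algebraic conditions that make product measures invariant. The basic example is $K$-exclusion.

The law of large numbers for these systems is understood. The density follows a conservation law $\rho_t+f(\rho)_x=0$, by Seppäläinen (1999) for totally asymmetric $K$-exclusion and by Bahadoran, Guiol, Ravishankar and Saada (2006) for general misanthrope processes. Seppäläinen (2001) showed that second class particles in totally asymmetric $K$-exclusion follow characteristics and shocks. His proof represents the process as an envelope of wedge processes, and he noted that the method was not available with jumps in both directions.

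For simple exclusion much more is known. Ferrari (1992) and Ferrari and Fontes (1994a,b) proved that fluctuations of order $\sqrt t$ are those of the initial configuration, transported along characteristics. Consequently the current is asymptotically Gaussian, and a second class particle in a shock performs a Brownian motion. Balázs (2003) proved a central limit theorem for the current in other models with product equilibria. Rezakhanlou (2002) and Seppäläinen (2002) treated general profiles for exclusion and for Hammersley's process. All these models have explicit equilibria.

We prove the Ferrari–Fontes limit theorems, and the law of large numbers for a second class particle, without equilibria, total asymmetry or concavity.

The obstacle is quantitative. Started from a flat configuration of density $\rho$, the current must be shown to equal $tf(\rho)+o(\sqrt t)$. Totally asymmetric $K$-exclusion can be written as a first-passage problem. For such problems the methods of Kesten (1993), Alexander (1997) and Tessera (2018) give errors of order $\sqrt{t\log t}$ or larger. Benjamini, Kalai and Schramm (2003) reduced the variance to $t/\log t$, and Chatterjee (2023) did the same for monotone growth models driven by Gaussian noise. One logarithm is not enough, because the passage from the variance to the mean costs more than that.

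We show that a logarithm can be gained on each of about $\log\log t$ time scales, and that the gains multiply. In terms of the interface $z$, whose increments are the occupation numbers, the outcome is

$$z(i,t)\le \max_{|j-i|\le 4t}\{z(j,0)+\rho(i-j)\}-tf(\rho)+o(\sqrt t),\tag{1.1}$$

together with the reverse inequality for the minimum. These hold simultaneously for all densities $\rho$ and all initial interfaces. They take the place of the envelope formula.

Several ingredients of the proof have precedents. Averaging over translations comes from Benjamini, Kalai and Schramm. Lemma 3.1 is an elementary relative of the global hypercontractivity of Keevash, Lifshitz, Long and Minzer (2024). Lemma 3.2 uses the coupling of Marton (1986). The new step is a noise sensitivity estimate in which whole time slabs are resampled. Unlike resampling of single variables, this can be iterated across scales.

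We do not prove that $f$ is differentiable everywhere. Regularity of limit shapes has recently been obtained for planar percolation models by OpenAI (2026) and by Janjigian, Rassoul-Agha and Seppäläinen (2026). Those results concern optimal paths, and they are not used here.

*Overview of the paper.* Section 2 contains the results. Section 3 proves the concentration inequality, and is independent of particle systems. Section 4 derives (1.1) and a comparison lemma. Section 5 proves the limit theorems.

*Notation.* Positive constants $c,C$ may change from line to line. We write $m(n)$ for any quantity of the form

$$m(n)=C\sqrt n\,\exp\{-c(\log\log n)^2\},$$

with constants that depend at most on $K$. Powers of $\log n$ can be absorbed into $m(n)$, and $m(n)=o(\sqrt n/\log^An)$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if, for every $A$, it fails with probability at most $n^{-A}$ for large $n$, uniformly in the other parameters. The symbol $o_P$ refers to convergence in probability, and $[x]$ is the integer part.

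## 2. Results

### 2.1. The process and its flux

Fix $K\in\mathbf N$ and functions $p,q:\{0,\dots,K\}^2\to[0,1]$. Both are nondecreasing in the first argument and nonincreasing in the second. Both vanish when the first argument is $0$ or the second is $K$. In configuration $\eta$, a particle jumps from $i$ to $i+1$ at rate $p(\eta(i),\eta(i+1))$, and from $i+1$ to $i$ at rate $q(\eta(i+1),\eta(i))$. The bound $1$ on the rates only fixes the unit of time. For $K$-exclusion, $p$ and $q$ are constant multiples of $(k,l)\mapsto\mathbf 1\{k\ge1,\,l\le K-1\}$.

Let $\mathcal Z$ be the set of interfaces $z:\mathbf Z\to\mathbf Z$ with $\eta(i)=z(i)-z(i-1)\in[0,K]$. Attach to each site an independent rate 2 Poisson process, whose epochs carry independent marks $U$, uniform on $[-1,1]$. At an epoch of site $i$,

- $z(i)$ decreases by one if $0<U\le p(\eta(i),\eta(i+1))$;
- $z(i)$ increases by one if $0<-U\le q(\eta(i+1),\eta(i))$.

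This defines random maps $\Phi_{s,t}:\mathcal Z\to\mathcal Z$. We write $z(\cdot,t)=\Phi_{0,t}z(\cdot,0)$, so that $z(i,0)-z(i,t)$ is the net current from $i$ to $i+1$. By the monotonicity of the rates, each update preserves the order of interfaces and the order of configurations $\eta$. It also commutes with the addition of integers. Hence, for real $c$,

$$z\le z'+c\quad\Longrightarrow\quad\Phi_{s,t}z\le\Phi_{s,t}z'+c.\tag{2.1}$$

In particular $\Phi_{s,t}$ does not increase distances in the supremum norm.

**Theorem 1.** *There is a function $f$ on $[0,K]$, with Lipschitz constant at most $4$ and $f(0)=f(K)=0$, for which the following holds w.o.p. For all initial interfaces, all $\rho\in[0,K]$, $|i|\le n$ and $0\le s\le t\le n$,*

$$\begin{aligned}
z(i,t)+(t-s)f(\rho)&\le\max_{|j-i|\le4(t-s)}\{z(j,s)+\rho(i-j)\}+m(n),\\
z(i,t)+(t-s)f(\rho)&\ge\min_{|j-i|\le4(t-s)}\{z(j,s)+\rho(i-j)\}-m(n).
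\end{aligned}\tag{2.2}$$

*Moreover, $\operatorname{Var}z(i,t)\le m(n)^2$ for every deterministic initial interface and $t\le n$.*

Taking $z(i,0)=[\rho i]$ shows that $f(\rho)$ is the asymptotic current at density $\rho$. So $f$ is the flux of the hydrodynamic equation.

### 2.2. Fluctuations and second class particles

Consider a sequence of processes with

$$z_n(i,0)=nu_0(i/n)+\sqrt n\,\zeta_n(i/n).\tag{2.3}$$

Here $u_0$ is a deterministic Lipschitz function with $0\le u_0'\le K$. We assume that the $\zeta_n$, extended by linear interpolation, are tight in $C(\mathbf R)$ with the topology of locally uniform convergence.

The next two theorems concern the profile $u_0(x)=\max(\alpha x,\beta x)$, where $0<\alpha\le\beta<K$ and $f$ is differentiable at $\alpha$ and $\beta$. If $\alpha<\beta$, put $v=(f(\beta)-f(\alpha))/(\beta-\alpha)$ and assume that the shock is nondegenerate:

$$f(\rho)>f(\alpha)+v(\rho-\alpha)\ \text{ for }\alpha<\rho<\beta,\qquad f'(\alpha)>v>f'(\beta).\tag{2.4}$$

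For $\zeta\in C(\mathbf R)$ define

$$U_n^\rho[\zeta](x,t)=\rho x-tf(\rho)+\sqrt n\,\zeta\Bigl(\frac{x-f'(\rho)t}{n}\Bigr),\qquad U_n[\zeta]=\max\bigl(U_n^\alpha[\zeta],U_n^\beta[\zeta]\bigr).$$

**Theorem 2.** *Under these assumptions, for every $L<\infty$,*

$$\sup_{|i|\le Ln,\ 0\le t\le Ln}\bigl|z_n(i,t)-U_n[\zeta_n](i,t)\bigr|=o_P(\sqrt n).$$

For example, let the initial occupation numbers be i.i.d. with mean $\rho\in(0,K)$ and variance $\sigma^2$, and let $z(0,0)=0$. If $f'(\rho)$ exists, Theorem 2 and Donsker's theorem give

$$\frac{z([xt],t)-t(\rho x-f(\rho))}{\sqrt t}\ \Rightarrow\ \mathcal N\bigl(0,\sigma^2|x-f'(\rho)|\bigr).$$

To define a second class particle, suppose $\eta(X(0),0)<K$ and set $\tilde z(i,0)=z(i,0)+\mathbf 1\{i\ge X(0)\}$. Run both interfaces with the same Poisson processes. The two configurations stay ordered and differ by one particle. Its position $X(t)$ satisfies

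$$\tilde z(i,t)=z(i,t)+\mathbf 1\{i\ge X(t)\}.$$

**Theorem 3.** *Let the variables $\eta(i,0)$ be independent of each other and of the Poisson processes. Let their law be $\mu_-$ for $i<0$ and $\mu_+$ for $i>0$, with means $\alpha,\beta$ as above and variances $\sigma_-^2,\sigma_+^2$. Suppose each of $\mu_\pm$ charges two consecutive integers. Let $\eta(0,0)<K$ and $X(0)=0$.*

(a) *If $\alpha=\beta=\rho$, then $X(t)/t\to f'(\rho)$ in probability.*

(b) *If $\alpha<\beta$, define $\zeta_n$ by* (2.3) *with $z_n(\cdot,0)=z(\cdot,0)$ and $z(0,0)=0$. Then for each $t>0$,*

$$X(nt)=vnt+\sqrt n\,\frac{\zeta_n((v-f'(\alpha))t)-\zeta_n((v-f'(\beta))t)}{\beta-\alpha}+o_P(\sqrt n).\tag{2.5}$$

*Hence the finite-dimensional distributions of $n^{-1/2}(X(nt)-vnt)$ converge to those of a Brownian motion with variance parameter*

$$\frac{\sigma_-^2(f'(\alpha)-v)+\sigma_+^2(v-f'(\beta))}{(\beta-\alpha)^2}.\tag{2.6}$$

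For totally asymmetric $K$-exclusion, where $p(k,l)=\mathbf 1\{k\ge1,l<K\}$ and $q=0$, we can take any $u_0$ in (2.3). Put

$$g(x)=\max_{0\le\rho\le K}\{f(\rho)-\rho x\},\qquad u(x,t)=\max_{|y-x|\le5t}\Bigl\{u_0(y)-tg\Bigl(\frac{x-y}t\Bigr)\Bigr\},$$

and let $I(x,t)$ be the set of maximizers $y$.

**Theorem 4.** *Consider totally asymmetric $K$-exclusion.*

(a)* W.o.p., for all initial interfaces, $|i|\le n$ and $0<t\le n$,*

$$\Bigl|z(i,t)-\sup_{k\in\mathbf Z}\Bigl\{z(k,0)-tg\Bigl(\frac{i-k}t\Bigr)\Bigr\}\Bigr|\le m(n).$$

(b) *Under* (2.3), *for every $x$ and $t>0$,*

$$z_n([nx],nt)=nu(x,t)+\sqrt n\max_{y\in I(x,t)}\zeta_n(y)+o_P(\sqrt n).$$

(c) *Suppose further that $I(x,t)=\{y^-,y^+\}$, and that the numbers $\rho^\pm=-g'((x-y^\pm)/t)$ exist and are distinct. Let $X_n$ be a second class particle in the $n$th process, such that $X_n(0)/n$ converges in probability to a point of $(y^-,y^+)$. Then*

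$$X_n(nt)=nx+\sqrt n\,\frac{\zeta_n(y^-)-\zeta_n(y^+)}{\rho^+-\rho^-}+o_P(\sqrt n).$$

### 2.3. Comments on the assumptions and results

*2.3.1. The hypotheses on the flux.* A Lipschitz function is differentiable almost everywhere, so the case $\alpha=\beta$ applies at almost every density in every model.

Shocks satisfying (2.4) exist whenever $\max f>0$. Indeed, for almost every level $c\in(0,\max f)$, the derivative $f'$ exists and is nonzero at every point of $\{f=c\}$. Each component of $\{f>c\}$ then satisfies (2.4) with $v=0$. Other speeds are obtained by applying this to $f(\rho)-v\rho$. Decreasing shocks reduce to increasing ones by exchanging particles and holes.

*2.3.2. The variances.* The variances in (2.6) are those of the initial distribution, which need not be stationary on either side. For simple exclusion with Bernoulli data, (2.6) is the formula of Ferrari and Fontes (1994a).

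*2.3.3. What remains open.* When $f''(\rho)\ne0$, the dynamical fluctuations are expected to have order $t^{1/3}$, far below our bound. We obtain no limit theorem for the unknown equilibria themselves. Our proof also needs (2.1), which can fail for longer jumps.

### 2.4. Generalization: concentration for functions of arrays

The estimate behind Theorem 1 uses two features of the dynamics. Changes of the noise at distant places do not add up, and translating the noise during a time interval costs little.

Let $\omega=(\omega_{a,x})$ be an array of i.i.d. variables in a standard Borel space, with finitely many rows $a$ and with columns $x\in\mathbf Z$. Call a measurable function $\Psi(\omega)$ *admissible of width $R$* if it depends on at most $R$ consecutive columns, and the following hold for every interval $I$ of rows.

**(A1)** If $\omega$ and $\omega'$ agree outside the rows of $I$, then

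$$|\Psi(\omega)-\Psi(\omega')|\le\max_x\#\{a\in I:\ \omega_{a,y}\ne\omega'_{a,y}\text{ for some $y$ with }|y-x|\le|I|\}.$$

**(A2)** If $\omega'$ is obtained from $\omega$ by translating all rows of $I$ one column in the same direction, then $|\Psi(\omega)-\Psi(\omega')|\le1$.

**Theorem 5.** *If $\Psi$ is admissible, with at most $n$ rows and width $n^2$, then $|\Psi-E\Psi|\le m(n)$ w.o.p. The constants are universal.*

## 3. Proof of the concentration inequality

Constants in this section are universal, and $\|\cdot\|$ is the $L^2$ norm. Admissibility is preserved by fixing the rows outside an interval, and by averaging functions of the same columns. By (A1), changing $s$ rows changes $\Psi$ by at most $s$.

### 3.1. Two lemmas

Let $\xi_1,\xi_2,\dots$ be finitely many independent variables, and let $E_j$ be integration over $\xi_j$. Put $T_j=\frac13\mathrm{Id}+\frac23E_j$ and $T=\prod_jT_j$.

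**Lemma 3.1.** *If changing any one $\xi_j$ changes $F$ by at most $1$, then*

$$E(TF)^4\le\|F\|^4+\|F\|^2.$$

*Proof.* Let $\varphi(y)=y^2+y$. Let $h$ be a vector in a Hilbert space, and let $d$ be a centered random vector with $|d|\le1$ and $E|d|^2=\sigma^2$. Write $|h+d/3|^2=|h|^2+Z$. Then

$$EZ=\tfrac19\sigma^2,\qquad EZ^2\le\tfrac89|h|^2\sigma^2+\tfrac2{81}\sigma^2.$$

Therefore

$$E\varphi(|h+d/3|^2)=\varphi(|h|^2)+(2|h|^2+1)EZ+EZ^2\le\varphi(|h|^2+\sigma^2).\tag{3.1}$$

Define

$$B_j=E\,\varphi\bigl(E[(T_1\cdots T_jF)^2\mid\xi_1,\dots,\xi_j]\bigr).$$

Fix $\xi_1,\dots,\xi_{j-1}$, and regard $T_1\cdots T_{j-1}F$ as a function of $\xi_j$ with values in $L^2(\xi_{j+1},\dots)$. It stays within distance $1$ of its mean, so (3.1) gives $B_j\le B_{j-1}$. Comparing the last term with $B_0$ yields $E\varphi((TF)^2)\le\varphi(\|F\|^2)$. ∎

The next lemma shows that, under a condition like (A1), small martingale increments carry little variance. Write $y^{(\lambda)}=\max(-\lambda,\min(y,\lambda))$.

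**Lemma 3.2.** *Let $\psi$ be a function of independent variables $y_{j,x}$, $1\le j\le k$, $1\le x\le r$, such that*

$$|\psi(y)-\psi(y')|\le\max_x\#\{j:y_{j,x}\ne y'_{j,x}\}.\tag{3.2}$$

*Let $\mathcal F_x$ be generated by the first $x$ columns, and put $\Delta_x=E[\psi|\mathcal F_x]-E[\psi|\mathcal F_{x-1}]$. For $1\le\lambda\le\sqrt k/2$,*

$$\Sigma:=\sum_xE[\Delta_x\Delta_x^{(\lambda)}]\le C\lambda\sqrt k\,\log(2r).$$

*Proof.* We find a change of measure that raises the mean of $\psi$ by order $\Sigma/\sqrt k$, and then realize it by changing few entries in each column.

Put

$$a_x=\Delta_x^{(\lambda)}-E[\Delta_x^{(\lambda)}|\mathcal F_{x-1}],\qquad b_x=E[\Delta_xa_x|\mathcal F_{x-1}],\qquad A_x=a_1+\dots+a_x.$$

Then $|a_x|\le2\lambda$, $\Sigma=\sum_xEb_x$, and

$$E[a_x^2|\mathcal F_{x-1}]\le b_x\le E[\Delta_x^2|\mathcal F_{x-1}].$$

Let $\tau$ be the first $x$ with $|A_x|\ge\sqrt k$, or $r$ if there is none. By Doob's inequality, $P(\tau<r)\le\Sigma/k$. The Efron–Stein inequality, applied to the $k$ rows, gives $\operatorname{Var}(\psi|\mathcal F_x)\le k/2$ for every $x$. Thus

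$$E\sum_{x>\tau}b_x\le\frac k2P(\tau<r)\le\frac\Sigma2.$$

Since $|A_{x\wedge\tau}|\le2\sqrt k$, the density $1+A_\tau/(8\sqrt k)$ defines a probability measure $Q$, and

$$\Sigma\le2E\sum_{x\le\tau}b_x=2E[\psi A_\tau]=16\sqrt k\,(E_Q\psi-E\psi).\tag{3.3}$$

Given $\mathcal F_{x-1}$, the $Q$-law of column $x$ has density

$$1+\frac{a_x\mathbf 1\{x\le\tau\}}{8\sqrt k+A_{(x-1)\wedge\tau}}$$

with respect to its $P$-law. This is within $\lambda/(3\sqrt k)$ of $1$. If we also condition on an initial segment of the column, the density of the rest of it is within $\lambda/\sqrt k$ of $1$. Its relative entropy is then at most $\lambda^2/k$.

Generate $y\sim Q$ and $y'\sim P$ one entry at a time, column after column, by maximal couplings of the conditional laws. Let $N_x$ be the number of disagreements in column $x$. By Pinsker's inequality, the Cauchy–Schwarz inequality and the chain rule for entropy, at any stage the conditional expectation of the number of further disagreements in the column is at most

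$$\Bigl(\frac k2\cdot\frac{\lambda^2}k\Bigr)^{1/2}\le\lambda.$$

Markov's inequality at successive stopping times gives $P(N_x\ge i\lceil2\lambda\rceil)\le2^{-i}$. By (3.2) and a union bound,

$$E_Q\psi-E\psi\le E\max_xN_x\le C\lambda\log(2r).$$

Insert this in (3.3). ∎

### 3.2. The gain from one scale

Fix the law of the entries and the width $R$. Let $V(s)$ be the supremum of $s^{-1}\operatorname{Var}\Psi$ over admissible functions with $s$ rows. The Efron–Stein inequality gives $V(s)\le1$.

**Proposition 3.1.** *For integers $s\ge\max(2,\log R)$,*

$$V(s^{100})\le\frac{CV(s)}{\log s}+\frac C{\sqrt s}.$$

*Proof.* Let $\Psi$ be admissible with $N=s^{100}$ rows and mean zero. Divide the rows into *slabs* of $s$ consecutive rows, and take the slabs as the variables $\xi_j$. Write the orthogonal Hoeffding decomposition as $\Psi=\sum_S\Psi_S$, where $S$ ranges over sets of slabs. Then $T\Psi_S=3^{-|S|}\Psi_S$. Since $\Psi$ is admissible as a function of any one slab,

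$$\sum_S|S|\,\|\Psi_S\|^2=\sum_j\|\Psi-E_j\Psi\|^2\le NV(s).$$

Splitting according to whether $|S|>M$ gives

$$\operatorname{Var}\Psi\le\frac{NV(s)}M+3^M\langle\Psi,T\Psi\rangle.$$

Choose $M$ so that $3^M=\sqrt s$. It remains to prove

$$\langle\Psi,T\Psi\rangle\le CN/s.\tag{3.4}$$

*Step 1: Averaging over translations.* Put $k=s^{24}$ and $w=ks$. Let $\vartheta$ translate the whole array by $w$ columns, and set

$$\bar\Psi=\frac1k\sum_{l=0}^{k-1}\Psi\circ\vartheta^l.$$

This function is admissible of width $R+kw$. By (A2), $|\Psi-\bar\Psi|\le kw=s^{49}$.

Group the slabs into *bands* of $k$ consecutive slabs, and let $E_G$ be integration over the band $G$. The operator $T$ is a positive semidefinite contraction, and every nonempty $S$ meets some band. Hence

$$\langle\Psi,T\Psi\rangle\le2s^{98}+2\sum_G\bigl\langle\bar\Psi-E_G\bar\Psi,\ T(\bar\Psi-E_G\bar\Psi)\bigr\rangle.\tag{3.5}$$

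*Step 2: A martingale across one band.* Fix $G$, and cut it into squares, the $x$th square consisting of the columns in $[xw,(x+1)w)$. Let $\mathcal F_x$ be generated by the rows outside $G$ and the squares with index at most $x$. Put

$$P_x=E[\,\cdot\,|\mathcal F_x]-E[\,\cdot\,|\mathcal F_{x-1}],\qquad\psi=\frac{\bar\Psi}{3s},\qquad\Delta_x=P_x\psi.$$

The $P_x$ are mutually orthogonal projections. They commute with $T$, because all these operators are built from integrations over sets of independent coordinates. So the summand of $G$ in (3.5) equals $9s^2\sum_x\langle\Delta_x,T\Delta_x\rangle$.

The Efron–Stein inequality over the $k$ slabs of $G$ gives

$$\sum_x\|P_x\Psi\|^2\le ks^2,\qquad\sum_x\|\Delta_x\|^2\le k.$$

Composition with $\vartheta$ shifts the index of $P_x$ by one. Thus $\|P_x\bar\Psi\|^2$ is at most the average of $k$ distinct terms of the first sum, and $\|\Delta_x\|\le1$. Also, changing one slab changes $\Delta_x$ by at most $2/3$. Lemma 3.1 now gives

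$$\sum_xE(T\Delta_x)^4\le2k.\tag{3.6}$$

Condition on the rows outside $G$, and let $y_{j,x}$ be the part of the $j$th slab of $G$ in the $x$th square. An interval of $2w+1$ columns meets at most three squares, so (A1) with $I=G$ shows that $\psi$ satisfies (3.2). It depends on at most $R+k+2$ squares, and $\log R\le s$. Lemma 3.2, with $\lambda=k^{1/4}$, gives

$$\sum_x\|\Delta_x^{(\lambda)}\|^2\le\sum_xE[\Delta_x\Delta_x^{(\lambda)}]\le Csk^{3/4}.\tag{3.7}$$

*Step 3: Small and large increments.* By (3.7) and the Cauchy–Schwarz inequality,

$$\sum_x\langle\Delta_x^{(\lambda)},T\Delta_x\rangle\le C\sqrt s\,k^{7/8}.$$

For the remainder we use $|\Delta_x-\Delta_x^{(\lambda)}|^{4/3}\le\lambda^{-2/3}\Delta_x^2$. Hölder's inequality and (3.6) give

$$\sum_x\langle\Delta_x-\Delta_x^{(\lambda)},T\Delta_x\rangle\le(\lambda^{-2/3}k)^{3/4}(2k)^{1/4}\le2k^{7/8}.$$

There are $N/(ks)$ bands. Hence (3.5) is at most

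$$2s^{98}+C\frac N{ks}\,s^{5/2}k^{7/8}=2s^{98}+CNs^{-3/2}.$$

This proves (3.4). ∎

### 3.3. Proof of Theorem 5

Take $R=n^2$ with $n$ large. Set $s_0=\lceil\exp\sqrt{\log n}\,\rceil$ and $s_{j+1}=s_j^{100}$. Let $J$ be the largest index with $s_J\le n^{1/4}$, so that $J\ge c\log\log n$. Proposition 3.1 gives

$$V(s_{j+1})\le(\log n)^{-1/3}V(s_j)+Cs_0^{-1/2}.$$

Therefore $V(s_J)\le\varepsilon_n:=\exp\{-c(\log\log n)^2\}$.

Expose the rows in blocks of $s_J$, the last block possibly shorter. The martingale increments of $\Psi$ are bounded by $s_J$. Given the earlier blocks, each increment is an admissible function of its own block. The conditional variances therefore sum to at most $n\varepsilon_n+s_J\le2n\varepsilon_n$. The inequality of Freedman (1975) gives

$$P(|\Psi-E\Psi|>y)\le2\exp\Bigl\{-\frac{y^2}{4n\varepsilon_n+2s_Jy}\Bigr\}.$$

Take $y=\sqrt{n\varepsilon_n}\,\log n$. ∎

## 4. Comparison with linear profiles

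### 4.1. Concentration of the interface

**Lemma 4.1.** *Fix $i\in\mathbf Z$ and $0\le s\le t\le n$.*

(a) *For each deterministic $z\in\mathcal Z$, w.o.p. $|\Phi_{s,t}z(i)-E\Phi_{s,t}z(i)|\le m(n)$.*

(b) *W.o.p. the following holds for all $z,z'\in\mathcal Z$ and $c\in\mathbf R$. If $z(j)\le z'(j)+c$ whenever $|j-i|\le4(t-s)+\log^2n$, then $\Phi_{s,t}z(i)\le\Phi_{s,t}z'(i)+c$.*

*Proof.* We may take $s=0$.

(a) Put $b=\lceil\log^2n\rceil$. Let $\omega_{a,x}$ consist of the marked epochs in the box $[xb,(x+1)b)\times(a-1,a]$. Call a box *good* if one of its sites has no epoch and none has more than $b$. A box is bad with probability at most $e^{-cb}$. Let $\hat\Phi$ be the flow obtained by erasing all epochs in bad boxes. Simultaneous epochs are processed from left to right, so that $\hat\Phi$ is defined for every array. It satisfies (2.1).

In one unit of time, $\hat\Phi$ changes each height by at most $b$. A site without epochs blocks influence. Hence the new heights in column $x$ depend only on the heights and boxes in columns $x-1,x,x+1$.

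We claim that $\Psi=\hat\Phi_{0,t}z(i)/(2Kb)$ is admissible of width $2n+1$. Changing one row changes the interface by at most $2b$, and by (2.1) this bound persists afterwards.

For (A1), let $\ell$ be its right-hand side. At the end of the interval $I$, a height in column $x$ depends only on boxes within $|I|$ columns of $x$. These differ in at most $\ell$ rows. So the two interfaces are within $2b\ell$ of each other everywhere, and remain so.

For (A2), translating the rows of $I$ conjugates the flow over $I$ by a shift of $b$ sites. Each of the two shifts moves an interface by at most $Kb$. This proves the claim.

Theorem 5 now gives the assertion for $\hat\Phi$. The two flows agree at $(i,t)$ unless one of $n(2n+1)$ boxes is bad. The number of epochs at $i$ bounds the displacement in both flows, so their expectations differ by $o(1)$.

(b) Put $r=4t+\log^2n$. Replacing $z$ by $\min(z,z'+[c])\in\mathcal Z$ does not change it within distance $r$ of $i$. A disagreement from farther away can reach $i$ only along a chain of at least $r$ epochs at successive sites. This has probability at most

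$$2P(\mathrm{Poisson}(2t)\ge r)\le2e^{2(e-1)t-r}\le2e^{-\log^2n}.$$

If there is no such chain, apply (2.1). ∎

### 4.2. Proof of Theorem 1

The variance bound follows from Lemma 4.1(a) and the Poisson bound on displacements.

Let $z^\rho(j)=[\rho j]$ and $e(t)=E\Phi_{0,t}z^\rho(0)$. By translation invariance and (2.1),

$$|E\Phi_{0,t}z^\rho(j)-\rho j-e(t)|\le2\qquad\text{for all }j.$$

Let $s,t\le n$. By Lemma 4.1(a), w.o.p. $\Phi_{0,s}z^\rho$ is within $m(n)$ of $z^\rho+e(s)$ on $[-5n,5n]$. By part (b), $\Phi_{0,s+t}z^\rho(0)$ is then w.o.p. within $m(n)$ of $\Phi_{s,s+t}z^\rho(0)+e(s)$. Both variables are concentrated, so

$$|e(s+t)-e(s)-e(t)|\le m(n).\tag{4.1}$$

For fixed constants, $m(2^jn)\le2^{j/2}m(n)$. Thus (4.1) shows that $e_\infty(t)=\lim_j2^{-j}e(2^jt)$ exists, is additive in $t$, and is within $m(n)$ of $e(t)$ for $t\le n$. Since $|e_\infty(t)|\le2t$, it is linear. Write $e_\infty(t)=-tf(\rho)$. Then

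$$|E\Phi_{0,t}z^\rho(j)-\rho j+tf(\rho)|\le m(n)\qquad(j\in\mathbf Z,\ t\le n).\tag{4.2}$$

The interfaces $z^0$ and $z^K$ do not move, so $f(0)=f(K)=0$.

Fix $\rho,i,s,t$. For any $z\in\mathcal Z$, put $c=\max_{|j-i|\le4(t-s)}\{z(j)-\rho j\}$. Then $z\le z^\rho+c+C\log^2n$ on the window of Lemma 4.1(b). That lemma and (4.2) prove the first inequality of (2.2) for these parameters, on an event that does not depend on $z$. The second inequality is proved in the same way.

Apply these inequalities to $z^{\rho'}$ with $s=0$ and $t=n$, divide by $n$, and let $n\to\infty$. This gives $|f(\rho)-f(\rho')|\le4|\rho-\rho'|$.

Finally take a union bound over $i$, integer $s,t$, and $\rho\in n^{-1}\mathbf Z\cap[0,K]$. W.o.p. no site of $[-10n,10n]$ has more than $\log^2n$ epochs in any interval $(a-1,a]$ with $a\le n$. Rounding $s,t,\rho$ therefore costs only $C\log^2n$. ∎

### 4.3. Barriers

Fix $L$, and put

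$$\mathcal D_n=\{(x,t):0\le t\le Ln,\ |x|\le5Ln-4t\}.$$

Let $\Omega_n$ be the event of Theorem 1 with $n$ replaced by $\lceil5Ln\rceil$, and let $m$ be the corresponding error term.

**Lemma 4.2.** *Let $\phi$ be $C^2$ on $\mathcal D_n$, with $0\le\phi_x\le K$. Suppose that for each $(x,t)\in\mathcal D_n$ there is an $r\ge1$ such that*

$$r\,[\phi_t+f(\phi_x)](x,t)\ge13r^2\Gamma+m,\tag{4.3}$$

*where $\Gamma$ bounds the absolute values of the second partial derivatives of $\phi$ on the cone*

$$\{(y,s):(t-r)\vee0\le s\le t,\ |y-x|\le4(t-s)\}.$$

*On $\Omega_n$, every evolution with $z\le\phi-m$ on the base of $\mathcal D_n$ satisfies $z\le\phi$ on $\mathcal D_n$.*

*If instead* (4.3) *holds with the sign of its left side reversed, then $z\ge\phi+m$ on the base implies $z\ge\phi$ on $\mathcal D_n$.*

*Proof.* We use induction on $\lceil t\rceil$. Given $(i,t)$, put $r'=\min(r,t)$ and apply (2.2) with $s=t-r'$ and $\rho=\phi_x(i,t)$. Taylor's formula gives

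$$z(i,t)\le\phi(i,t)-r'[\phi_t+f(\phi_x)](i,t)+13r'^2\Gamma+m-m\mathbf 1\{r'=t\}.$$

If $r'=r$, use (4.3). If $r'=t<r$, the last two terms cancel, and (4.3) gives $\phi_t+f(\phi_x)\ge13r'\Gamma$. In both cases $z(i,t)\le\phi(i,t)$. The lower bound is symmetric. ∎

## 5. Proofs of the limit theorems

### 5.1. Proof of Theorem 2

We prove a one-sided statement, which is also needed for second class particles. Theorem 2 follows from it by tightness, since $z_n(\cdot,0)=U_n[\zeta_n](\cdot,0)$.

**Proposition 5.1.** *Let $\alpha,\beta$ be as in Theorem 2. Let $\mathcal K\subset C(\mathbf R)$ be compact and $\varepsilon>0$. For large $n$, the following hold on $\Omega_n$ for all $\zeta\in\mathcal K$ and all initial interfaces:*

$$\begin{aligned}
z(\cdot,0)\le U_n[\zeta](\cdot,0)&\ \Longrightarrow\ z\le U_n[\zeta]+\varepsilon\sqrt n\ \text{ on }\mathcal D_n,\\
z(\cdot,0)\ge U_n[\zeta](\cdot,0)&\ \Longrightarrow\ z\ge U_n[\zeta]-\varepsilon\sqrt n\ \text{ on }\mathcal D_n.
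\end{aligned}$$

*Proof.* We use the hypotheses only on the base of $\mathcal D_n$, so only the values of $\zeta$ on $[-9L,9L]$ matter. There the elements of $\mathcal K$ can be approximated from above and from below by finitely many smooth functions. It therefore suffices to treat one smooth $\zeta$, and to obtain the error $(L+1)\varepsilon\sqrt n$. Constants may now depend on $\zeta,L,\alpha,\beta$ and $f$. Write $U^\rho=U_n^\rho[\zeta]$. All barriers below have $0\le\phi_x\le K$ for large $n$.

For $\rho\in\{\alpha,\beta\}$, put $\phi=U^\rho-\varepsilon t/\sqrt n-m$. Differentiability of $f$ at $\rho$ gives, uniformly on $\mathcal D_n$,

$$\phi_t+f(\phi_x)=-(\varepsilon+o(1))n^{-1/2},\qquad\Gamma\le Cn^{-3/2}.$$

As $m=o(\sqrt n)$, Lemma 4.2 applies with $r=\kappa n$ for a small constant $\kappa$. This proves the lower bound. If $\alpha=\beta$, the upper bound is symmetric.

Now let $\alpha<\beta$. We round the corner of $\max(U^\alpha,U^\beta)$. Put

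$$M=\frac{\sqrt n}{\log^2n},\qquad w=\frac{U^\beta-U^\alpha}2,\qquad\chi(w)=|w|-M\log\Bigl(1+\frac{|w|}M\Bigr),$$

$$\phi=\frac{U^\alpha+U^\beta}2+\chi(w)+\frac{\varepsilon t}{\sqrt n}+M\log n.$$

Here $\chi'(w)=w/(M+|w|)$ and $\chi''(w)=M/(M+|w|)^2$. Since $|w|\le Cn$ and $m=o(M)$, for large $n$ we have

$$U_n[\zeta]+m\le\phi\le U_n[\zeta]+(L+1)\varepsilon\sqrt n.$$

It remains to check (4.3).

Let $\theta=(1+\chi'(w))/2$ and $\rho_\theta=(1-\theta)\alpha+\theta\beta$. By (2.4), there is a $c_0>0$ such that

$$f(\rho_\theta)-(1-\theta)f(\alpha)-\theta f(\beta)\ge2c_0\theta(1-\theta).$$

Differentiating $\phi$ gives

$$\phi_t+f(\phi_x)\ge2c_0\theta(1-\theta)+\varepsilon n^{-1/2}+\mathcal E,$$

where

$$\mathcal E=f(\phi_x)-f(\rho_\theta)-(1-\theta)f'(\alpha)(U^\alpha_x-\alpha)-\theta f'(\beta)(U^\beta_x-\beta).$$

Since $\phi_x=(1-\theta)U_x^\alpha+\theta U^\beta_x$ and $f$ is Lipschitz, $|\mathcal E|\le C_1n^{-1/2}$.

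If $c_0\theta(1-\theta)\ge C_1n^{-1/2}$, the first term absorbs $\mathcal E$. Otherwise $\phi_x$ and $\rho_\theta$ are both within $O(n^{-1/2})$ of $\alpha$, or both within that distance of $\beta$. Differentiability then gives $\mathcal E=o(n^{-1/2})$ uniformly. Using $\theta(1-\theta)\ge M/(4(M+|w|))$, we obtain in both cases

$$\phi_t+f(\phi_x)\ge\frac{c_0M}{4(M+|w|)}+\frac\varepsilon{2\sqrt n}.\tag{5.1}$$

Choose $r=\kappa(M+|w(x,t)|)$. The gradient of $w$ is bounded. So for small $\kappa$, the quantity $M+|w|$ stays above half its value at $(x,t)$ throughout the cone. Hence

$$13r^2\Gamma\le Cr^2\Bigl(\frac M{(M+|w|)^2}+n^{-3/2}\Bigr)\le C\kappa^2M+\frac{C\kappa r}{\sqrt n}.$$

By (5.1), the left side of (4.3) is at least $c_0\kappa M/4+\varepsilon r/(2\sqrt n)$. Thus (4.3) holds if $\kappa$ is small and then $n$ is large. ∎

### 5.2. Proof of Theorem 3

Following an idea of Rezakhanlou (1995), we control one second class particle through a large group of them. A group of $\delta\sqrt n$ particles is visible in Proposition 5.1, yet for small $\delta$ it barely changes the initial distribution.

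Fix $t,\varepsilon,\delta>0$, and put $N=\lceil\delta\sqrt n\rceil$. Normalize $z(0,0)=0$ and define $\zeta_n$ by (2.3). By Donsker's theorem, $\zeta_n$ converges weakly to a two-sided Brownian motion with variance parameters $\sigma_-^2$ and $\sigma_+^2$.

*Adding particles.* Let $\mu_+$ charge $a$ and $a+1$. Put $\eta^0=\eta(\cdot,0)$. For $j<N$, obtain $\eta^{j+1}$ from $\eta^j$ by adding a particle at a uniformly chosen site of $[1,\varepsilon n]$ with occupation $a$. With probability tending to one, all $N$ additions are possible.

Condition on the set $A$ of sites in $[1,\varepsilon n]$ where $\eta^0\in\{a,a+1\}$, and on the configuration outside $A$. The sites of $A$ with occupation $a+1$ form a uniformly chosen subset of binomial size. Passing to $\eta^j$ increases this size by $j$. Shifting a binomial law by one changes it in total variation by its largest atom, and $|A|\ge c\varepsilon n$ with probability tending to one. Therefore

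$$\max_{j\le N}d_{\rm TV}(\eta^j,\eta^0)\le C\delta/\sqrt\varepsilon+o(1).\tag{5.2}$$

Let $X^j$ be the discrepancy between the processes started from $\eta^j$ and $\eta^{j+1}$. Normalize their interfaces so that $z^0=z$ and

$$z^j(i,s)=z^0(i,s)+\#\{l<j:X^l(s)\le i\}.\tag{5.3}$$

Let $Y^j$ be a second class particle started at the origin in the background $\eta^j$. Initially $z^j+\mathbf 1\{\cdot\ge0\}\ge z^{j+1}$. This order is preserved, so $Y^j\le X^j$ at all times.

Let $h:\mathbf R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,\varepsilon]$ and to $1$ on $[2\varepsilon,\infty)$. The functions $\tilde\zeta_n=\zeta_n+Nh/\sqrt n$ are tight, and $z^N(\cdot,0)\ge U_n[\tilde\zeta_n](\cdot,0)$. Proposition 5.1 and (5.3) give, uniformly over sites $|y|\le Ln$,

$$\#\{j<N:X^j(nt)>y\}\le N-\bigl(U_n[\tilde\zeta_n]-U_n[\zeta_n]\bigr)(y,nt)+o_P(\sqrt n).\tag{5.4}$$

*Upper bound in* (a). Take $y=\lceil n(f'(\rho)t+2\varepsilon)\rceil$. The difference in (5.4) equals $N$, so $N^{-1}\sum_{j<N}P(X^j(nt)>y)\to0$. By (5.2) and $Y^j\le X^j$,

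$$\limsup_nP(X(nt)>y)\le C\delta/\sqrt\varepsilon.$$

Let $\delta\to0$.

*Upper bound in* (b). Let $\Xi(\eta^0)$ be the right side of (2.5) without its error term. It is a function of the initial configuration, and

$$|\Xi(\eta^j)-\Xi(\eta^0)|\le N/(\beta-\alpha).$$

Whenever $(y-vnt)/\sqrt n$ is tight, the tightness of $\zeta_n$ gives

$$(U^\beta_n[\zeta_n]-U_n^\alpha[\zeta_n])(y,nt)=(\beta-\alpha)(y-\Xi(\eta^0))+o_P(\sqrt n).\tag{5.5}$$

Fix $\kappa>0$. Choose $2\varepsilon<t\min(f'(\alpha)-v,\,v-f'(\beta))$ and $\delta<\kappa(\beta-\alpha)/2$. Take $y=\lceil\Xi(\eta^0)+\kappa\sqrt n\rceil$.

With probability tending to one, (5.5) shows that $U_n[\zeta_n]=U_n^\beta[\zeta_n]$ at $(y,nt)$, and also $h(y/n-f'(\beta)t)=1$. The difference in (5.4) is then at least $N$. Consequently

$$\begin{aligned}
P\bigl(X(nt)>\Xi(\eta^0)+2\kappa\sqrt n\bigr)
&\le\frac1N\sum_{j<N}P\bigl(Y^j(nt)>\Xi(\eta^j)+2\kappa\sqrt n\bigr)+\frac{C\delta}{\sqrt\varepsilon}+o(1)\\
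&\le\frac1N\sum_{j<N}P(X^j(nt)>y)+\frac{C\delta}{\sqrt\varepsilon}+o(1)\\
&=\frac{C\delta}{\sqrt\varepsilon}+o(1).
\end{aligned}$$

Again let $\delta\to0$.

*Lower bounds.* Add the particles in $[-\varepsilon n,-1]$ instead, using $\mu_-$. Then $Y^j\ge X^j$. Take $h=0$ on $(-\infty,-2\varepsilon]$ and $h=1$ on $[-\varepsilon,\infty)$. Now $z^N(\cdot,0)\le U_n[\tilde\zeta_n](\cdot,0)$, so

$$\#\{j<N:X^j(nt)\le y\}\le\bigl(U_n[\tilde\zeta_n]-U_n[\zeta_n]\bigr)(y,nt)+o_P(\sqrt n).$$

In (a), the difference vanishes at $y=[n(f'(\rho)t-2\varepsilon)]$.

In (b), take $y=[\Xi(\eta^0)-\kappa\sqrt n]$. With probability tending to one, passing to $\tilde\zeta_n$ leaves $U_n^\alpha$ unchanged at $(y,nt)$. It raises $U_n^\beta$ by at most $N$, which by (5.5) is less than the gap between the two. So the difference vanishes here too. The total variation argument finishes both cases as before.

Finally, $v-f'(\alpha)<0<v-f'(\beta)$. The two terms in the numerator of (2.5) therefore converge to independent Brownian motions, which gives (2.6). ∎

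### 5.3. Proof of Theorem 4

Put

$$\Lambda_k(i)=K\min(i-k,0),\qquad a(x,t)=-E\Phi_{0,t}\Lambda_0(x),\qquad G(x,t)=tg(x/t).$$

Every $z\in\mathcal Z$ satisfies $z\ge z(k)+\Lambda_k$, with equality at $k$. An epoch with positive mark replaces $z(i)$ by

$$\max\{z(i)-1,\ z(i-1),\ z(i+1)-K\}.$$

So the flow commutes with finite maxima. Together with Lemma 4.1(b), this gives the envelope formula of Seppäläinen (1999): w.o.p.,

$$z(i,t)=\max_{k\in W}\{z(k,0)+\Phi_{0,t}\Lambda_k(i)\}\tag{5.6}$$

for all initial interfaces and all finite intervals $W\supset\{k:|k-i|\le4t+\log^2n\}$.

**Lemma 5.1.** *For $x\in\mathbf Z$ and $0<t\le n$, $|a(x,t)-G(x,t)|\le m(n)$.*

*Proof.* Since $\Lambda_0\le z^\rho$ for every $\rho$, (4.2) gives $a\ge G-m(n)$. For the other direction we adapt the convex hull argument of Alexander (1997).

Apply (5.6) to $z^\rho$ at $i=0$. Lemma 4.1(a) and (4.2) give, for $s\le n$,

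$$\inf_{x\in\mathbf Z}\{a(x,s)+\rho x\}\le sf(\rho)+m(n).$$

The increments of $a(\cdot,s)$ lie in $[-K,0]$. By convex duality, its convex envelope is therefore at most $G(\cdot,s)+m(n)$. So for $x\in\mathbf Z$ there are integers $x_1,x_2$ and $\theta\in[\frac12,1]$ with

$$\frac x2=\theta x_1+(1-\theta)x_2,\qquad\theta a(x_1,s)+(1-\theta)a(x_2,s)\le G(x/2,s)+m(n).$$

Let $D(s)=\sup_x\{a(x,s)-G(x,s)\}$. Restarting at time $s$ from the wedge at $x_1$ gives

$$a(x,2s)\le a(x_1,s)+a(x-x_1,s)\le a(x_1,s)+G(x-x_1,s)+D(s).$$

Now $x-x_1=(2\theta-1)x_1+(2-2\theta)x_2$ is a convex combination. Convexity of $G(\cdot,s)$ and the bound $G\le a+m(n)$ yield

$$a(x,2s)\le2\theta a(x_1,s)+2(1-\theta)a(x_2,s)+D(s)+m(n).$$

As $2G(x/2,s)=G(x,2s)$, it follows that $D(2s)\le D(s)+m(n)$.

For $s\le1$, both $a(x,s)$ and $G(x,s)$ are within $2$ of $-\Lambda_0(x)$, so $D(s)\le4$. At most $1+\log_2n$ doublings complete the proof. ∎

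By Lemmas 4.1(a) and 5.1, w.o.p. we may replace $\Phi_{0,t}\Lambda_k(i)$ by $-G(i-k,t)$ in (5.6), with error $m(n)$, simultaneously for all $|k|\le10n$. Since $f$ is 4-Lipschitz and vanishes at $0$ and $K$, we have $G(x,t)=-\Lambda_0(x)$ for $|x|\ge4t$. So indices outside $W$ do not increase the resulting maximum. A union bound and rounding of times, as in Section 4.2, prove (a).

For (b), part (a) shows that $n^{-1/2}(z_n([nx],nt)-nu(x,t))$ differs by $o_P(1)$ from

$$\max_{|y-x|\le5t}\bigl\{\sqrt n\,[u_0(y)-G(x-y,t)-u(x,t)]+\zeta_n(y)\bigr\}.$$

With $\zeta_n$ replaced by a fixed continuous $\zeta$, this converges to $\max_{I(x,t)}\zeta$. The expression is 1-Lipschitz in $\zeta$, so the convergence is uniform on compact sets. Tightness gives (b).

For (c), fix $r\in\mathbf R$, and put $i=[nx+r\sqrt n]$ and $W=\{k:|k-nx|\le5nt\}$. Let $Z^+$ and $Z^-$ be the maxima in (5.6) at $(i,nt)$, restricted to $k\ge X_n(0)$ and to $k<X_n(0)$ respectively. W.o.p.,

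$$z_n(i,nt)=\max(Z^-,Z^+),\qquad\tilde z_n(i,nt)=\max(Z^-,Z^++1).$$

Thus $X_n(nt)\le i$ exactly when $Z^+\ge Z^-$. This is the variational representation of the second class particle in Seppäläinen (2001).

Replace the wedges by $-G$ again. The maximizers of the two restricted problems, divided by $n$, converge in probability to $y^\pm$. The one-sided derivatives of the convex function $g$ are continuous at any point where $g'$ exists. So the argument for (b) gives

$$Z^\pm=nu(x,t)+\sqrt n\,\bigl(\zeta_n(y^\pm)+\rho^\pm r\bigr)+o_P(\sqrt n).$$

By convexity $\rho^+>\rho^-$. Put $r_n=(\zeta_n(y^-)-\zeta_n(y^+))/(\rho^+-\rho^-)$, and fix $\varepsilon>0$. Outside an event of vanishing probability, $r>r_n+\varepsilon$ implies $X_n(nt)\le i$, and $r<r_n-\varepsilon$ implies $X_n(nt)>i$. The sequence $r_n$ is tight, so applying this to a finite grid of values of $r$ proves (c). ∎
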